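\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,fullpage}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}

\title{Variable Coefficient Singular Integrals: A Theorem of Bateman--Thiele}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $x\mapsto P_x$ be any measurable family of real polynomials of degree at most $d$, with linear terms allowed. We prove that the operator
\[ \mathrm{p.v.}\int f(x-t,y-P_x(t))\,\frac{dt}{t} \]
is bounded on $L^p(\R^2)$ for $1<p\le 2$, with norm depending only on $d$ and $p$. Consequently, the Hilbert transform along a measurable one-variable vector field is bounded for all $1<p<\infty$, which removes the restriction $p>3/2$ from the theorem of Bateman and Thiele. The proof approximates the polynomials by a tree that serves all vertical frequencies at once, and bounds the maximal function of this tree by a convexity argument.
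\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the Hilbert transform along a polynomial curve whose coefficients vary with the first coordinate of the base point,
\begin{equation}\label{e:H}
H_Pf(x,y):=\mathrm{p.v.}\int_\R f(x-t,y-P_x(t))\,\frac{dt}{t}.
\end{equation}
Here $x\mapsto P_x$ is a measurable map from $\R$ to the space $\mathscr P_d$ of real polynomials of degree at most $d$. We assume neither regularity nor curvature.

\subsection{History}
After a Fourier transform in $y$, the operator \eqref{e:H} becomes a linearized maximally modulated Hilbert transform. Its $L^2$ boundedness therefore follows from Carleson's theorem \cite{C,F} when $d=1$, from the theorem of Stein and Wainger \cite{SW} when there are no linear terms, and from Lie's polynomial Carleson theorem \cite{L1,ZK} in general. Krause \cite{K} proved the lattice version of the Stein--Wainger theorem. His application of it is of the same kind: the operators
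\[ \sum_{m\neq0} f(x-m,y-v(x)P(m))K(m), \]
with $K$ a Calder\'on--Zygmund kernel and $P$ free of linear terms, are bounded on $\ell^2$ uniformly in $v$. All of these deductions rest on Plancherel's theorem, and give nothing for $p\ne2$.

\subsection{Beyond Plancherel's Theorem}
In the plane, the $L^p$ theory is well understood when linear terms are absent. Guo, Hickman, Lie and Roos \cite{GHLR} treated the curves $v(x)|t|^\alpha$, $0<\alpha\ne1$, for all $1<p<\infty$, and Lie \cite{L2} treated much more general curved families.

A linear term introduces modulation invariance. The basic example is $P_x(t)=v(x)t$, the Hilbert transform along a one-variable vector field. It is a model for Stein's conjecture on Lipschitz vector fields; see Lacey and Li \cite{LL}. Bateman \cite{B} proved $L^p$ bounds for all $1<p<\infty$ when the frequency in $y$ is confined to one dyadic band. Bateman and Thiele \cite{BT} summed the bands, and proved that for every measurable $v$ the operator is bounded on $L^p(\R^2)$ for $3/2<p<\infty$. To our knowledge, the range $1<p\le3/2$ has remained open, and no exponent $p<2$ was known for the full class $\mathscr P_d$ with $d\ge2$. The recent UMD-valued Carleson theorem of Di Plinio \cite{DP} does not apply, since the modulations in \eqref{e:H} act on $L^p(\R)$ as translations and not as scalars.

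\subsection{Main Results}
We obtain all exponents below $2$, in every degree.

\begin{mthm}\label{t:main}
Let $d\ge1$ and $1<p\le2$. For every measurable $P:\R\to\mathscr P_d$ and every $f\in C_c^\infty(\R^2)$,
\[ \|H_Pf\|_{L^p(\R^2)}\lesssim_{d,p}\|f\|_{L^p(\R^2)}. \]
\end{mthm}

Combined with \cite{BT}, this gives the full range for vector fields.

\begin{mcor}
For every measurable $v:\R\to\R$ and every $1<p<\infty$,
\[ \Big\|\,\mathrm{p.v.}\int f(x-t,y-v(x)t)\,\frac{dt}t\Big\|_{L^p(\R^2)}\lesssim_p\|f\|_{L^p(\R^2)}. \]
\end{mcor}

The case $p=2$ of Theorem \ref{t:main} is Lie's theorem, which our argument recovers along the way. We do not treat $p>2$ when $d\geq2$, nor the lattice operators of \cite{K}.

At a single frequency $2^l$ in $y$, time-frequency analysis sorts the points $x$ into clusters, on each of which the curves can be replaced by vertical translates of one curve. Allowing about $N$ clusters over each point leaves an error of size $N^{-c}$ on $L^2$. To sum over $l$ in $L^p$, one needs a Kakeya-type maximal inequality for the tubes of all the clusters. The inequality used in \cite{BT} is an $L^2$ estimate which loses a fixed power of $N$, and this limits the range of $p$.

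We make two changes. First, we show that the clusters can be chosen to be \emph{nested in $l$}, at a polynomial cost in $N$ (Theorem \ref{t:trees}). Second, we show that for nested clusters the maximal inequality holds for $p$ arbitrarily close to $1$, with a loss of only $N^\epsilon$ (Theorem \ref{t:max}).

Several ingredients are borrowed. The plan of combining single-band estimates with a maximal inequality is that of \cite{LL,BT}. Decomposing by density goes back to Fefferman \cite{F}. Listing the large Fourier coefficients outside an exceptional set goes back to Carleson \cite{C}; see also \cite{DP}. We use the bootstrapping argument of Nagel, Stein and Wainger \cite{NSW}, and a Bellman function of a type familiar from \cite{NTV}. The pruning procedure in the appendix resembles the quantile summaries of \cite{SBAS}.

\subsection{Structure}
In \S\ref{s:rev} we pass to a dyadic model and recall some martingale estimates. In \S\ref{s:trees} we introduce cluster trees and prove two square function estimates, which are combined in \S\ref{s:max} to give the maximal inequality. In \S\ref{s:app} we decompose the operator, and in \S\ref{s:an} we estimate the pieces. The trees are constructed in Appendix \ref{s:A}.

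\subsection{Notation}
Set $e(t):=e^{2\pi it}$. Implicit constants may depend on $d$ and on exponents such as $p,\beta,\epsilon$, but never on the polynomials or on the number of scales.

An interval $J$ has left and right halves $J_-,J_+$ and, if dyadic, a parent $\hat J$. We write $\E_J$ for the average over $J$, and
\[ h_J:=\one_{J_+}-\one_{J_-},\qquad \tilde h_J:=h_{J_+}-h_{J_-},\qquad \Delta_Ju:=\E_J(h_Ju). \]
On functions of two variables, $\E_J$ and $\Delta_J$ act in the first variable, while convolutions and Fourier multipliers act in the second. The Hardy--Littlewood maximal operators in the two variables are $M_1,M_2$. For $\lambda\in\mathscr P_d$, put
\[ f^\lambda(t,y):=f(t,y+\lambda(t)),\qquad \|\lambda\|_J:=|J|\sup_J|\lambda'|. \]
Then $\|\lambda\|_{J'}\le\frac{|J'|}{|J|}\|\lambda\|_J$ for $J'\subset J$, and van der Corput's lemma \cite{SW} gives
\begin{equation}\label{e:vdc}
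|\E_{J_\pm}e(\lambda)|\lesssim\|\lambda\|_J^{-1/d}.
\end{equation}

Let $\varphi_l(y):=2^l(1+2^l|y|)^{-2}$. We use freely that $\varphi_l*\varphi_m\approx\varphi_{\min(l,m)}$, and that $\varphi_l(y+z)\approx\varphi_l(y)$ for $|z|\lesssim2^{-l}$. For such $z$, and for $u$ with frequencies in $[-2^l,2^l]$,
\begin{equation}\label{e:bern}
|u(y+z)|\lesssim\varphi_l*|u|(y),\qquad |u(y+z)-u(y)|\lesssim2^l|z|\,\varphi_l*|u|(y).
\end{equation}
Let $\Pi_{\le l}$ have multiplier $\chi(2^{-l}\eta)$, where $\chi$ is smooth and $\one_{[-1/2,1/2]}\le\chi\le\one_{[-1,1]}$, and let $\Pi_l:=\Pi_{\le l}-\Pi_{\le l-1}$. Inserting a nonnegative Schwartz kernel with frequencies in $[-2^{l-1},2^{l-1}]$ shows that
\begin{equation}\label{e:pos}
\varphi_l*u\lesssim M_2(\Pi_{\le l}u)\qquad\text{for }u\ge0.
\end{equation}

\section{A Review of Martingale Estimates}\label{s:rev}

\subsection{The Dyadic Model}
Put $Q_x(t):=-P_x(x-t)$. Then $H_Pf(x,y)$ is the Hilbert transform of $t\mapsto f^{Q_x}(t,y)$, evaluated at $x$. We recall Petermichl's formula \cite{P}. Let $J$ run over a partition of $\R$ into intervals of length $r$, and average the kernel $r^{-1}\sum_J\tilde h_J(x)h_J(t)$ over the translates of the partition. The result is $r^{-1}k((x-t)/r)$, where $k$ is odd, Lipschitz and compactly supported, and $\int_0^\infty k=1/8$. Integrating against $dr/r$ gives $\frac1{8(x-t)}$.

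By Minkowski's inequality and Fatou's lemma, it is thus enough to consider one dyadic system, finitely many scales, and a single top interval $I$. From now on, $\D$ is the set of dyadic subintervals of $I$ above some fixed minimal length. The letters $J,R$ denote members of $\D$, and norms are taken on $I\times\R$. Theorem \ref{t:main} is reduced to the following statement.

\begin{thm}\label{t:dy}
For $1<p\le2$, the operator
\[ Tf(x,y):=\sum_{J\ni x}\tilde h_J(x)\,\Delta_J(f^{Q_x})(y) \]
satisfies $\|Tf\|_p\lesssim\|f\|_p$.
\end{thm}

\subsection{The Estimates}
Below, $\|n\|^2\mu^{-\beta}$ means $0$ when $n=0$ and $\mu=0$.

\begin{lemma}\label{l:cvx}
Let $0<\beta<1$. Let $n_\pm$ be vectors in a Hilbert space and $\mu_\pm\ge0$, with $n_\pm=0$ if $\mu_\pm=0$. If $(n,\mu)$ is the midpoint of $(n_\pm,\mu_\pm)$, then
\[ \|n_+-n_-\|^2\mu^{-\beta}\lesssim\tfrac12\sum_\pm\|n_\pm\|^2\mu_\pm^{-\beta}-\|n\|^2\mu^{-\beta}. \]
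\end{lemma}
\begin{proof}
The second derivative of $\|n\|^2\mu^{-\beta}$ in the direction $(\dot n,\dot\mu)$ is
\[ \mu^{-\beta}\Big(2\|\dot n\|^2-4\beta\frac{\dot\mu}\mu\operatorname{Re}\langle n,\dot n\rangle+\beta(\beta+1)\frac{\dot\mu^2}{\mu^2}\|n\|^2\Big)\ge(1-\beta)\mu^{-\beta}\|\dot n\|^2. \]
Integrate along the segment, on which $\mu$ is at most twice its midpoint value.
\end{proof}

The next lemma is a variant of an inequality of Wilson \cite{W}.

\begin{lemma}\label{l:wil}
For each $x\in E\subset I$, let $\cS(x)$ be a measurably chosen set of consecutive intervals containing $x$. Call $x$ \emph{active} in $J$ if some member of $\cS(x)$ lies in $J$, and let $\nu_J$ be the density in $J$ of the active points. For $0<\beta<1$ and any scalars $a_J$,
\[ \int_E\Big|\sum_{J\in\cS(x)}a_J\tilde h_J(x)\Big|^2dx\lesssim\sum_J|J|\,\nu_J^\beta\,|a_J|^2. \]
\end{lemma}
\begin{proof}
Keep only the intervals with $2^{-k-1}<\nu_J\le2^{-k}$. The partial sums $\sigma_J:=\sum_{J'\supset J}a_{J'}\tilde h_{J'}$ are constant on the quarters of $J$ and form a martingale. Let $\sigma^*$ be its maximal function. If the sum over $\cS(x)$ exceeds $2s$ in modulus, then $x$ is active in one of the maximal retained intervals with $\sup_J|\sigma_J|>s$. The set of such $x$ therefore has measure at most $4\cdot2^{-k}|\{\sigma^*>s\}|$. By Doob's inequality, the integral is $\lesssim2^{-k}\sum|J||a_J|^2$. Now sum over $k\ge0$ by Cauchy--Schwarz.
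\end{proof}

For positive linear operators $B_l$ and $1<p<2$, interpolation between $L^p(\ell^p)$ and $L^p(\ell^\infty)$ gives, as in \cite{NSW},
\begin{equation}\label{e:nsw}
\|(B_lf_l)\|_{L^p(\ell^2)}\le\Big(\sup_l\|B_l\|_{p\to p}\Big)^{p/2}\,\Big\|\sup_lB_l\Big\|_{p\to p}^{1-p/2}\,\|(f_l)\|_{L^p(\ell^2)}.
\end{equation}

Finally, let $\Phi\ge0$ be a nonzero integrable function on $I$. For $j\in\mathbb Z$ and a maximal $R$ with $\E_R\Phi>2^{j-1}$, the \emph{layer} $(j,R)$ consists of the $J\subset R$ such that $\E_{J'}\Phi\le2^j$ whenever $J\subset J'\subset R$. We discard empty layers. The layers partition $\D$, and by the maximal theorem
\begin{equation}\label{e:lay}
\sum_{(j,R)}2^{js}|R|\lesssim\|\Phi\|_s^s,\qquad s>1.
\end{equation}

\section{Cluster Trees and Square Function Estimates}\label{s:trees}

\begin{definition}
A \emph{cluster tree of size $N$} consists of finite sets $\Theta_l$, $l\in\mathbb Z$, of \emph{clusters}. Each cluster $\theta$ carries an interval $J_\theta$, a measurable set $E_\theta\subset J_\theta$, and a polynomial $\lambda_\theta\in\mathscr P_d$. We require that only finitely many distinct triples $(E_\theta,J_\theta,\lambda_\theta)$ occur, and that the following hold for each $l$.
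\begin{itemize}
\item The sets $E_\theta$, $\theta\in\Theta_l$, are disjoint.
\item Each $\theta\in\Theta_l$ has a parent $\hat\theta\in\Theta_{l-1}$, with
\begin{equation}\label{e:nest}
E_\theta\subset E_{\hat\theta},\qquad J_\theta\subset J_{\hat\theta},\qquad\sup_{J_\theta}|\lambda_\theta-\lambda_{\hat\theta}|\le4\cdot2^{-l}.
\end{equation}
\item For every $R$,
\begin{equation}\label{e:pack}
\sum_{\theta\in\Theta_l:\ E_\theta\cap R\ne\emptyset}|J_\theta\cap R|\le N|R|.
\end{equation}
\end{itemize}
The tree \emph{covers} $(x,J,l)$ if there is $\theta\in\Theta_l$ with $x\in E_\theta\cap J$, $J\subset J_\theta$, and $\|Q_x-\lambda_\theta\|_J\le3\cdot2^{-l}$.
\end{definition}

Covering passes to the subintervals of $J$ that contain $x$. The following theorem says that a bounded number of trees do almost as well as any one polynomial, at every location and frequency. We prove it in Appendix \ref{s:A}.

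\begin{thm}\label{t:trees}
There are $c_0,C_0>0$, depending only on $d$, such that for each $0<\kappa\le1/2$ there exist $2^d$ cluster trees of size $\kappa^{-C_0}$ with the following property. For every $J_0\in\D$, $\lambda\in\mathscr P_d$ and $l\in\mathbb Z$, there is a set $X_\kappa(J_0,\lambda,l)$ of measure $\lesssim\kappa|J_0|$ such that one of the trees covers $(x,J,l)$ whenever
\[ x\in J\subset J_0,\qquad x\notin X_\kappa(J_0,\lambda,l),\qquad\|Q_x-\lambda\|_J\le c_02^{-l}. \]
\end{thm}

\subsection{Square Function Estimates}
Fix a cluster tree of size $N\geq1$ and an exponent $0<\beta<1$. Put $\mu_{\theta,J}:=\E_J\one_{E_\theta}$.

\begin{lemma}\label{l:emb}
Fix $l$, $R$ and a measurable set $F\subset R$. For $\theta\in\Theta_l$ and $J\subset J_\theta\cap R$, let $c_{\theta,J}\ge0$ satisfy the Carleson condition $\sum_{J\subset J'}c_{\theta,J}\le A|J'|$ for all $J'$. Then
\[ \sum_{\theta,J}(\E_J\one_{E_\theta\cap F})^\beta c_{\theta,J}\lesssim A\,(N|R|)^{1-\beta}|F|^\beta. \]
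\end{lemma}
\begin{proof}
By Carleson's embedding and Kolmogorov's inequality, the sum over $J$ is at most
\[ A\int_{J_\theta\cap R}(M_1\one_{E_\theta\cap F})^\beta\lesssim A\,|J_\theta\cap R|^{1-\beta}|E_\theta\cap F|^\beta. \]
Sum over $\theta$ using H\"older's inequality and \eqref{e:pack}.
\end{proof}

Our first square function estimate concerns one frequency at a time.

\begin{lemma}\label{l:F}
Let $1<p<2$, $a:=2-p$, $l,m\in\mathbb Z$, and $0\le u\le w\in L^p$. For $\theta\in\Theta_l$, suppose that $|u_\theta|\le\varphi_m*u^{\lambda_\theta}$ on $J_\theta\times\R$, and set $W_{\theta,J}:=\varphi_m*\E_Jw^{\lambda_\theta}$. Then
\[ \sum_{\theta\in\Theta_l}\sum_{J\subset J_\theta}|J|\,\mu_{\theta,J}^\beta\int\big(|\Delta_Ju_\theta|^2+\one_{J=J_\theta}|\E_Ju_\theta|^2\big)W_{\theta,J}^{-a}\,dy\lesssim N^{1-\beta}\iint u^2w^{-a}. \]
\end{lemma}
\begin{proof}
Let $z:=(u^2w^{-a})^{1/p}$ and $\Phi(t):=\|z(t,\cdot)\|_p$. Since $u=z^{p/2}w^{a/2}$ and $p/2+a/2=1$, H\"older's and Minkowski's inequalities give
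\[ \mathcal I_{\theta,J}:=\int|\E_Ju_\theta|^2W_{\theta,J}^{-a}\,dy\le\int(\varphi_m*\E_Jz^{\lambda_\theta})^p\,dy\lesssim(\E_J\Phi)^p. \]
So if $J\subset J_\theta$ is in the layer $(j,R)$ of $\Phi$, then $\mathcal I_{\theta,J}$ and $\mathcal I_{\theta,J_\pm}$ are $O(2^{jp})$. Lemma \ref{l:cvx}, with exponent $a$ and for each fixed $y$, yields
\[ |J|\int|\Delta_Ju_\theta|^2W_{\theta,J}^{-a}\,dy\lesssim\sum_\pm|J_\pm|\,\mathcal I_{\theta,J_\pm}-|J|\,\mathcal I_{\theta,J}. \]
The right side telescopes. Hence Lemma \ref{l:emb} applies to the layer, with $F=R$ and $A\lesssim2^{jp}$. Sum over the layers by \eqref{e:lay}.
\end{proof}

The second estimate involves all frequencies, and is the reason for nesting the clusters. Let $\psi_l:=2^lh_{[0,2^{-l})}$ and $\check\psi_l(y):=\psi_l(-y)$. Then
\begin{equation}\label{e:tent}
\psi_l*\check\psi_l=\Lambda_{l+1}-\Lambda_l,\qquad\Lambda_l(y):=2^l(1-2^l|y|)_+\lesssim\varphi_l(y).
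\end{equation}
Let $G\subset I\times\R$ have finite measure. Let $g_{J,l}$ be finitely many functions with $\sum|g_{J,l}|\le\one_G$, such that $g_{J,l}(x,\cdot)=0$ unless $x\in E_\theta\cap J$ for some $\theta\in\Theta_l$ with $J\subset J_\theta$. Fix $k\ge0$. For $\theta\in\Theta_l$, set
\begin{equation}\label{e:gam}
\gamma_{\theta,J}:=\one_{E_\theta}\sum_{J'\subsetneq J}\ \sum_{l'\ge l}\psi_{l-k}*g_{J',l'},
\end{equation}
and define $\gamma^+_{\theta,J}$ in the same way, but including $J'=J$.

\begin{lemma}\label{l:G}
Uniformly in $k$ and $N$,
\[ \sum_l\sum_{\theta\in\Theta_l}\sum_{J\subset J_\theta}|J|\,\mu_{\theta,J}^{-\beta}\big(\|\Delta_J\gamma_{\theta,J}\|_2^2+\one_{J=J_\theta}\|\E_J\gamma^+_{\theta,J}\|_2^2\big)\lesssim|G|. \]
\end{lemma}
\begin{proof}
Put $B_{\theta,J}:=|J|\mu_{\theta,J}^{-\beta}\|\E_J\gamma_{\theta,J}\|_2^2$, and define $B^+_{\theta,J}$ likewise from $\gamma^+_{\theta,J}$. If $J$ is minimal then $\gamma_{\theta,J}=0$. Otherwise $\gamma_{\theta,J}=\gamma^+_{\theta,J_\pm}$ on $J_\pm$, so Lemma \ref{l:cvx} gives
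\[ |J|\,\mu_{\theta,J}^{-\beta}\|\Delta_J\gamma_{\theta,J}\|_2^2\lesssim B^+_{\theta,J_+}+B^+_{\theta,J_-}-B_{\theta,J}. \]
After telescoping, it suffices to bound $\Sigma:=\sum_{l,\theta,J}(B^+_{\theta,J}-B_{\theta,J})$. Expanding the differences of squares, and summing first in $l$ and $\theta$, we find
\begin{equation}\label{e:TT}
\Sigma\le2\sum_{J,l_1}\iint|g_{J,l_1}(x,y)|\ \E_{x'\in J}\sum_{J',l_2}\big(|K|*|g_{J',l_2}|\big)(x',y)\,dx\,dy,
\end{equation}
where
\[ K:=\sum_{l\le\min(n,l_2)}b_l\ \psi_{l-k}*\check\psi_{l-k},\qquad b_l:=\mu_{\theta_l(x),J}^{-\beta}. \]
Here $\theta_l(x)\in\Theta_l$ is the cluster containing $x$, and $n$ is the largest $l\le l_1$ with $x'\in E_{\theta_l(x)}$. Points $x'$ with no such $l$ contribute nothing. We have used that the sets $E_{\theta_l(x)}$ decrease as $l$ increases.

For the same reason, $b_l$ is nondecreasing. So for $0<s<b_n$ we have $\{l\le n:b_l>s\}=[n_s,n]$, where $n_s\ge-\infty$ does not depend on $l_2$. With $\varphi_{-\infty}:=0$, \eqref{e:tent} gives
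\[ |K|\lesssim\Big(\int_0^{b_n}(\varphi_{n-k}+\varphi_{n_s-k})\,ds\Big)*\varphi_{l_2-k}. \]
The innermost sum in \eqref{e:TT} is therefore $\lesssim b_n\,M_2\tilde g(x',y)$, where
\[ \tilde g:=\sum_{J',l_2}\varphi_{l_2-k}*|g_{J',l_2}|. \]
By duality with $M_2$, we have $\|\tilde g\|_r\lesssim|G|^{1/r}$ for $1<r<\infty$.

Now fix $x,J,l_1$ and $\nu>0$. The points $x'\in J$ with $\mu_{\theta_n(x),J}\le\nu$ all lie in the largest of the nested sets $E_{\theta_l(x)}\cap J$ that has density at most $\nu$ in $J$. Hence $\E_{x'\in J}b_n^{q'}\lesssim1$, provided $q<\infty$ is so large that $\beta q'<1$. Two applications of H\"older's inequality give
\[ \Sigma\lesssim\iint_G\big(M_1(M_2\tilde g)^q\big)^{1/q}\lesssim|G|^{1-\frac1{2q}}\|\tilde g\|_{2q}\lesssim|G|.\qedhere \]
\end{proof}

\section{The Maximal Operator}\label{s:max}

The maximal operator of a cluster tree is
\[ \M f(x,y):=\sup\big\{\varphi_l*\E_J|f|^{\lambda_\theta}(y):\ l\in\mathbb Z,\ \theta\in\Theta_l,\ x\in E_\theta\cap J,\ J\subset J_\theta\big\}. \]
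For $l,\theta,J$ as in the supremum, passing to an ancestor of $\theta$ by \eqref{e:nest} shows that
\begin{equation}\label{e:anc}
\varphi_m*\E_J|f|^{\lambda_\theta}(y')\lesssim\M f(x,y)\qquad\text{if }m\le l\text{ and }|y-y'|\lesssim2^{-m}.
\end{equation}

\begin{thm}\label{t:max}
For $1<p<2$ and $\epsilon>0$, we have $\|\M f\|_p\lesssim N^\epsilon\|f\|_p$. The same bound holds on $L^p(\ell^2)$.
\end{thm}
\begin{proof}
The second claim follows from the first by linearizing and using \eqref{e:nsw}. By Marcinkiewicz interpolation, it suffices to bound the weak type $(p,p)$ norm $\mathfrak M$ of $\M$. This norm is finite, because only finitely many polynomials occur. Define $\mathcal Nf$ like $\M f$, with $|\E_J(\Pi_{\le l}f)^{\lambda_\theta}|$ in place of $\varphi_l*\E_J|f|^{\lambda_\theta}$. By \eqref{e:pos}, $\M f\lesssim M_2\mathcal N|f|$.

Let $\|f\|_p=1$. Since $\widehat{\psi_0}$ does not vanish on $1/4\le|\eta|\le1$, we can write $\Pi_mf=\check\psi_m*f_m$, where the $f_m$ are again smooth Littlewood--Paley pieces of $f$. Thus $w:=(\sum_m|f_m|^2)^{1/2}$ has $\|w\|_p\lesssim1$. For $\theta\in\Theta_l$,
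\begin{equation}\label{e:tel}
(\Pi_{\le l}f)^{\lambda_\theta}-(\Pi_{\le l-1}f)^{\lambda_{\hat\theta}}=\sum_{k\ge0}\check\psi_{l-k}*u^k_\theta,
\end{equation}
where $u^0_\theta:=f_l^{\lambda_\theta}$, and $u^k_\theta:=f_{l-k}^{\lambda_\theta}-f_{l-k}^{\lambda_{\hat\theta}}$ for $k\ge1$. By \eqref{e:bern} and \eqref{e:nest},
\[ |u_\theta^k|\lesssim2^{-k}\varphi_{l-k}*|f_{l-k}|^{\lambda_\theta}\qquad\text{on }J_\theta\times\R. \]
Summing \eqref{e:tel} over a cluster and its ancestors recovers $(\Pi_{\le l}f)^{\lambda_\theta}$. The series converges absolutely by Bernstein's inequality.

Given a set $G_0$ of finite positive measure, put
\[ \sigma:=C\,\mathfrak M\,|G_0|^{-1/p},\qquad G:=G_0\cap\{\M w\le\sigma\}, \]
with $C$ so large that $|G|\ge|G_0|/2$. Restrict the supremum in $\mathcal N$ to finitely many $l$, and linearize it on $G$. This produces functions $g_{J,l}$ as in Lemma \ref{l:G}, and turns $\iint_G\mathcal Nf$ into
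\begin{align*}
&\sum_{k,l}\sum_{\theta\in\Theta_l}\sum_{J\subset J_\theta}|J|\int\E_Ju^k_\theta\cdot\E_J(\gamma^+_{\theta,J}-\gamma_{\theta,J})\,dy\\
&\qquad=\sum_{k,l}\sum_{\theta\in\Theta_l}\sum_{J\subset J_\theta}|J|\int\big(\Delta_Ju^k_\theta\cdot\Delta_J\gamma_{\theta,J}+\one_{J=J_\theta}\,\E_Ju^k_\theta\cdot\E_J\gamma^+_{\theta,J}\big)\,dy.
\end{align*}
Here $\gamma,\gamma^+$ depend on $k$ as in \eqref{e:gam}, and the equality is the Haar expansion of $u_\theta^k$ on $J_\theta$.

If a factor involving $\gamma$ or $\gamma^+$ is nonzero at $y$, then $G$ contains a point $(x,y')$ with $x\in E_\theta\cap J$ and $|y-y'|\le2^{k-l}$. In that case \eqref{e:anc} gives $\varphi_{l-k}*\E_Jw^{\lambda_\theta}(y)\lesssim\sigma$. We now apply Cauchy--Schwarz, Lemma \ref{l:F} with $m=l-k$ and $u=|f_m|$, and Lemma \ref{l:G}. Since $\sum_m|f_m|^2w^{p-2}=w^p$, we obtain
\[ \iint_G\mathcal Nf\lesssim\sum_{k\ge0}2^{-k}\big(\sigma^{2-p}N^{1-\beta}\big)^{1/2}|G|^{1/2}\lesssim N^{(1-\beta)/2}\,\mathfrak M^{1-p/2}\,|G_0|^{1-1/p}. \]
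This bounds the weak type $(p,p)$ norm of $\mathcal N$. As $M_2$ is bounded on $L^{p,\infty}$, it follows that $\mathfrak M\lesssim N^{(1-\beta)/2}\mathfrak M^{1-p/2}$. Thus $\mathfrak M\lesssim N^{(1-\beta)/p}$, and we take $\beta$ close to $1$.
\end{proof}

Changing the constant term of $Q_x$ translates the output in $y$, and affects none of our norms. So, when working with one tree, we may assume by \eqref{e:nest} that
\begin{equation}\label{e:norm}
|Q_x(x)-\lambda_\theta(x)|\lesssim2^{-l}\qquad\text{whenever }\theta\in\Theta_l,\ x\in E_\theta.
\end{equation}
We will also need tubes somewhat thinner than those of the tree.

\begin{lemma}\label{l:bd}
Let $n\ge1$. On a measurable set of pairs $(x,l)$, let $J(x,l)$ be a measurable choice of interval such that the tree covers $(x,J(x,l),l-n)$. Put $B_lf(x,\cdot):=\varphi_l*\E_{J(x,l)}f^{Q_x}$ for these pairs, and $B_lf(x,\cdot):=0$ otherwise. For $1<p<2$ and $\epsilon>0$,
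\[ \|(B_lf_l)\|_{L^p(\ell^2)}\lesssim(N^\epsilon+n^2)\,\|(f_l)\|_{L^p(\ell^2)}. \]
\end{lemma}
\begin{proof}
Taking the norm in $y$ first and then using the maximal theorem, we see that $\|B_l\|_{p\to p}\lesssim1$. Since $\D$ is finite, $\mathfrak B:=\|\sup_lB_l\|_{p\to p}$ is finite. Let $f\ge0$. Apply \eqref{e:pos} and write $\Pi_{\le l}=\Pi_{\le l-n}+\sum_{0\le k<n}\Pi_{l-k}$. By the covering hypothesis, \eqref{e:norm} and \eqref{e:bern},
\[ \sup_lB_lf\lesssim M_2\Big(\M f+\sum_{0\le k<n}\Big(\sum_l(B_l|\Pi_{l-k}f|)^2\Big)^{1/2}\Big). \]
Theorem \ref{t:max} and \eqref{e:nsw} give $\mathfrak B\lesssim N^\epsilon+n\mathfrak B^{1-p/2}$. Hence $\mathfrak B\lesssim N^\epsilon+n^2$, and \eqref{e:nsw} finishes the proof.
\end{proof}

\section{Approximations}\label{s:app}

For $i\ge1$, the \emph{$i$-trees} are the trees given by Theorem \ref{t:trees} with $\kappa=2^{-i}$. They have size $N=2^{C_0i}$. Say that $J\ni x$ is \emph{$i$-admissible} for $(x,l)$ if
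\begin{itemize}
\item some $i$-tree covers $(x,J,l-i)$, and
\item for each $J'\ni x$ with $|J'|\le2^{-i}|J|$, some $i$-tree covers $(x,J',l)$.
\end{itemize}
Admissibility passes to subintervals containing $x$. By Theorem \ref{t:trees}, $J$ is $i$-admissible whenever
\begin{equation}\label{e:adm}
x\in J\subset J_0,\quad\|Q_x-\lambda\|_J\le c_02^{i-l},\quad x\notin Y_i(J_0,\lambda,l):=X_{2^{-i}}(J_0,\lambda,l)\cup X_{2^{-i}}(J_0,\lambda,l-i).
\end{equation}
Letting $\lambda$ range over a countable dense set, we see that for almost every $x$, and all $l$, each $J\ni x$ is $i$-admissible for some $i$.

Let $\cS_i(x,l)$ consist of the intervals that are $i$-admissible, but not $i'$-admissible for any $i'<i$. These intervals are consecutive. Define
\[ T_if(x,y):=\sum_l\sum_{J\in\cS_i(x,l)}\tilde h_J(x)\,\Delta_J\big((\Pi_lf)^{Q_x}\big)(y). \]
Then $Tf=\sum_iT_if$ on the dense class of $f$ whose frequencies in $y$ lie in a compact subset of $\R\setminus\{0\}$. Theorem \ref{t:dy} follows by interpolation from the next proposition.

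\begin{proposition}\label{p:main}
There is $c=c(d)>0$ such that, for $1<p<2$ and $\epsilon>0$,
\[ \|T_i\|_{p\to p}\lesssim2^{\epsilon i},\qquad\|T_i\|_{2\to2}\lesssim2^{-ci}. \]
\end{proposition}

Fix $i$. We call the $2i$ largest members of $\cS_i(x,l)$, or all of them if there are fewer, the \emph{boundary intervals}. Let $\cS(x,l)$ be the set of the remaining ones. If $\cS(x,l)$ is nonempty, then some $i$-tree covers $(x,J,l)$, where $J$ is the $(i+1)$-st largest member of $\cS_i(x,l)$. Assign $(x,l)$ to the first such tree, and let $\theta\in\Theta_l$ be the cluster containing $x$. All members of $\cS(x,l)$ lie in $J_\theta$, and
\begin{equation}\label{e:geo}
\sum_{J\in\cS(x,l)}\|Q_x-\lambda_\theta\|_J\le6\cdot2^{-i-l}.
\end{equation}
We treat the $2^d$ trees one at a time, replacing $\cS(x,l)$ by the empty set for pairs assigned to other trees.

\section{Analytic Estimates}\label{s:an}

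We now prove Proposition \ref{p:main}.

\subsection{The $L^p$ Estimate}
Let $\|f\|_p=1$. The $l$-th term of $T_if$ has frequencies $|\eta|\approx2^l$, so it suffices to bound the sequence of these terms in $L^p(\ell^2)$. By \eqref{e:bern} and Lemma \ref{l:bd} with $n=i$, the boundary intervals contribute $O(i(N^\epsilon+i^2))$.

For the other intervals, assume \eqref{e:norm} and put $z:=Q_x(x)-\lambda_\theta(x)$. On $J\ni x$ we have $|Q_x-\lambda_\theta-z|\le\|Q_x-\lambda_\theta\|_J$. By \eqref{e:bern} and \eqref{e:geo}, the sum over $\cS(x,l)$ equals
\[ U_l(x,y+z)+O\big(\M\Pi_lf(x,y)\big),\qquad U_l(x,y):=\sum_{J\in\cS(x,l)}\tilde h_J(x)\,\Delta_J\big((\Pi_lf)^{\lambda_\theta}\big)(y). \]
Theorem \ref{t:max} handles the error. Also $|U_l(x,y+z)|\lesssim M_2U_l(x,y)$, so by the Fefferman--Stein inequality it remains to bound $U:=(\sum_l|U_l|^2)^{1/2}$.

Let $w:=(\sum_l|\Pi_lf|^2)^{1/2}$ and $\sigma>0$. At a point $(x,y)$ where $\M w\le\sigma$, every term of $U_l$ satisfies $\varphi_l*\E_Jw^{\lambda_\theta}(y)\le\sigma$. For each $y$, set the other coefficients equal to zero and apply Lemma \ref{l:wil} on each $E_\theta$, noting that $\nu_J\le\mu_{\theta,J}$. Lemma \ref{l:F} with $m=l$ then gives
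\[ \iint_{\{\M w\le\sigma\}}U^2\lesssim\sigma^{2-p}N^{1-\beta}\sum_l\iint|\Pi_lf|^2w^{p-2}\lesssim\sigma^{2-p}N^{1-\beta}. \]
Together with Theorem \ref{t:max}, this yields $|\{U>\sigma\}|\lesssim N^\epsilon\sigma^{-p}$ for every $\epsilon>0$ and $1<p<2$. Marcinkiewicz interpolation gives $\|U\|_p\lesssim N^\epsilon$, and the first estimate follows.

\subsection{The $L^2$ Estimate}
By Plancherel's theorem in $y$, we may fix $l$ and $2^{l-2}\le|\eta|\le2^l$, and estimate
\[ \sum_{J\in\cS_i(x,l)}\tilde h_J(x)\,\Delta_J\big(e(\eta Q_x)u\big),\qquad u\in L^2(I). \]
By \eqref{e:geo}, this is dominated by $i\,\mathcal Au+2^{-i}M_1u$, plus one term $|V|$ for each tree, where
\[ \mathcal Au(x):=\sup_{J\in\cS_i(x,l)}|\Delta_J(e(\eta Q_x)u)|,\qquad V(x):=\sum_{J\in\cS(x,l)}a_{\theta,J}\,\tilde h_J(x), \]
and $a_{\theta,J}:=\Delta_J(e(\eta\lambda_\theta)u)$.

Form the layers of $\Phi:=|u|^{3/2}$, and attach to $(j,R)$ the height $\alpha:=2^{2j/3}$. By \eqref{e:lay},
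\begin{equation}\label{e:lay2}
\sum_{(j,R)}\alpha^2|R|\lesssim\|u\|_2^2.
\end{equation}
Fix a layer and put $\tau:=2^{-i/(10d)}$. For $J\subset R$ and $\lambda\in\mathscr P_d$, call $(J,\lambda)$ \emph{large} if
\[ \sum_\pm\big|\E_{J_\pm}(e(\eta\lambda)u)\big|>\tau\alpha. \]

\begin{lemma}\label{l:list}
There is a set $F\subset R$ with $|F|\lesssim\tau|R|$ and the following property. If $(J',\lambda)$ is large, and some $J\in\cS_i(x,l)$ satisfies $J\subset J'$ and $\|Q_x-\lambda\|_J\le3\cdot2^{-l}$, then $x\in F$.
\end{lemma}
\begin{proof}
For bounded $i$ we may take $F=R$, so let $i$ be sufficiently big. Go through the intervals $J\subset R$ in order of decreasing length, and select pairs $(J_\nu,\lambda_\nu)$ as follows. As long as fewer than $\tau^{-5}$ of the selected intervals contain $J$, select a large pair $(J,\lambda)$, if there is one, such that
\[ \|\lambda-\lambda_\nu\|_J>\tau^{-5d}2^{-l}=2^{i/2-l}\qquad\text{for all previously selected }J_\nu\supset J. \]
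Let $\Sigma:=\sum_\nu|J_\nu|$ and $b:=\sum_\nu\zeta_\nu\,e(\eta\lambda_\nu)\one_{J_\nu}$. Here $\zeta_\nu$ is unimodular and constant on each half of $J_\nu$, and is chosen so that $\int ub\ge\tau\alpha\Sigma/2$.

By \eqref{e:vdc}, the $\nu$-th summand of $b$ has inner product $O(\tau^5|J_\nu|)$ with each of the fewer than $\tau^{-5}$ earlier summands that it overlaps. Thus $\|b\|_2^2\lesssim\Sigma$, while $\|b\|_\infty\lesssim\tau^{-5}$. It follows that
\[ \tau\alpha\Sigma\lesssim\|u\one_R\|_{3/2}\|b\|_3\lesssim\alpha|R|^{2/3}(\tau^{-5}\Sigma)^{1/3}, \]
that is, $\Sigma\lesssim\tau^{-4}|R|$. Set
\[ F:=\Big\{\sum_\nu\one_{J_\nu}\ge\tau^{-5}\Big\}\cup\bigcup_\nu\big(J_\nu\cap Y_{i-1}(J_\nu,\lambda_\nu,l)\big). \]
Then $|F|\lesssim(\tau^5+2^{-i})\Sigma\lesssim\tau|R|$.

Let $x,J,J',\lambda$ be as in the statement, and suppose that $x\notin F$. Then the selection at $J'$ stopped for lack of candidates. So some $J_\nu\supset J'$ has $\|\lambda-\lambda_\nu\|_{J'}\le2^{i/2-l}$. Hence $\|Q_x-\lambda_\nu\|_J\le c_02^{i-1-l}$, and $J$ is $(i-1)$-admissible by \eqref{e:adm}. This contradicts $J\in\cS_i(x,l)$.
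\end{proof}

If $J\in\cS_i(x,l)$ lies in the layer, then the lemma with $\lambda=Q_x$ shows that
\[ |\Delta_J(e(\eta Q_x)u)|\le\alpha(\tau+\one_F(x)). \]
By \eqref{e:lay2}, $\|\mathcal Au\|_2^2\lesssim\tau\|u\|_2^2$.

For $V$, Lemma \ref{l:wil} gives
\begin{equation}\label{e:V}
\|V\|_2^2\lesssim\sum_{\theta\in\Theta_l}\sum_{J\subset J_\theta}|J|\,\nu_{\theta,J}^\beta\,|a_{\theta,J}|^2,
\end{equation}
where $\nu_{\theta,J}$ is the density of the points of $E_\theta$ that are active in $J$. Divide the terms with $J$ in the layer $(j,R)$ into two groups.

In the first group, $(J',\lambda_\theta)$ is large for some $J\subset J'\subset J_\theta\cap R$. By Lemma \ref{l:list} and \eqref{e:geo}, the active points lie in $F$. By orthogonality of martingale differences, the numbers $|J||a_{\theta,J}|^2$ satisfy the Carleson condition with $A\lesssim\alpha^2$.

In the second group there is no such $J'$. The averages of $e(\eta\lambda_\theta)u$ over the halves of these intervals are at most $\tau\alpha$ in modulus, and the group contains every interval between a member and $J_\theta\cap R$. So the Carleson condition holds with $A\le\tau^2\alpha^2$.

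By Lemma \ref{l:emb}, the layer contributes $\lesssim N^{1-\beta}(\tau^\beta+\tau^2)\alpha^2|R|$ to \eqref{e:V}. Choose $\beta=\beta(d)\in[1/2,1)$ so that $N^{1-\beta}\le\tau^{-1/4}$. Then \eqref{e:lay2} gives $\|V\|_2^2\lesssim\tau^{1/4}\|u\|_2^2$. This proves Proposition \ref{p:main}, and with it Theorem \ref{t:main}.

\appendix
\section{The Proof of Theorem \ref{t:trees}}\label{s:A}

We first build an object that does not refer to frequency.

\begin{definition}
A \emph{branching system of width $N$} assigns to each $J\in\D$ a measurable partition of $J$ into at most $N$ \emph{cells}, so that each cell of $J$ lies in a cell of $\hat J$. Each cell is labelled by a polynomial. We write $q_{J,x}$ for the label of the cell of $J$ containing $x$.
\end{definition}

We use the two shifted dyadic grids $\{2^j([0,1)+m\pm(-1)^j/3):j,m\in\mathbb Z\}$. Let $\rho^\pm(\xi,\xi')$ be the infimum of the lengths of the grid intervals containing both points. Then
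\begin{equation}\label{e:third}
|\xi-\xi'|\le\min_\pm\rho^\pm(\xi,\xi')\le6|\xi-\xi'|.
\end{equation}

\subsection{One Coefficient}

\begin{lemma}\label{l:one}
Let $b:I\to\R$ be measurable, $0<\kappa\le1/2$, and $\rho\in\{\rho^+,\rho^-\}$. There is a branching system of width $\kappa^{-3}$, with constant labels $c_{J,x}$, with the following property. For all $J_0\in\D$, $\xi\in\R$, $k\ge1$ and $s>0$, there are a set $X$ with $|X|\le3\kappa|J_0|$, and a family $\mathcal J$ of subintervals of $J_0$ of total length at most $4\kappa^{-3}|J_0|$. If
\[ x\in J_*\subset J_0,\qquad x\notin X,\qquad\rho(b(x),\xi)\le s|J_*|^{-k}, \]
then some $J_1\in\mathcal J$ contains $J_*$ and satisfies
\begin{equation}\label{e:one}
\rho(c_{J,x},\xi)\le s\max(|J|,|J_*|)^{-k}\qquad\text{whenever }x\in J\subset J_1.
\end{equation}
\end{lemma}
\begin{proof}
For a grid interval $\omega$, let $\omega^*$ be its sibling, and let $m_J(\omega):=\E_J\one_{b\in\omega}$. Call $\omega$ \emph{heavy at $J$} if $m_J(\omega)\ge\kappa$.

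\smallskip
\textbf{Step One: the construction.}
We define finite sets $C_J\subset\R$ from the top down. Start with $C_{\hat J}$, or with the empty set if $J=I$. Among the intervals that are heavy at $J$ and miss this set, take a disjoint family of maximal cardinality. The heavy subintervals of each member form a chain, whose intersection has $m_J$-measure at least $\kappa$. Add one point from each such intersection. Now every interval heavy at $J$ contains a point.

Next, repeat the following for as long as possible. Find $\omega$ such that $\omega$ and $\omega^*$ both contain points, and either
\begin{enumerate}
\item[(a)] $m_J(\omega)<\kappa^2$, and $\omega^*$ is heavy at some $J'\supset J$, while $\omega$ is not heavy at any $J''$ with $J\subset J''\subsetneq J'$; or
\item[(b)] $m_J(\omega)<\kappa^3$ and $m_J(\omega^*)\ge\kappa^2$.
\end{enumerate}
Delete the points in $\omega$; we say that $\omega$ is \emph{cleared at $J$}. The resulting set is $C_J$. Because $\omega^*$ keeps its points,
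\begin{equation}\label{e:last}
\text{an interval loses its last point only when an interval containing it is cleared.}
\end{equation}
In particular, $C_J$ meets every interval that is heavy at $J$.

For minimal $J\ni x$, let $c_{J,x}$ be the point of $C_J$ that is $\rho$-nearest to $b(x)$. Going upwards, let $c_{\hat J,x}$ be the point of $C_{\hat J}$ that is $\rho$-nearest to $c_{J,x}$. Break ties by taking the least point. The cells are the level sets of these labels.

\smallskip
\textbf{Step Two: the width.}
Suppose that $\omega$ and $\omega^*$ each contain a point of $C_J$. The more recently added of the two points was chosen in a heavy interval missing the other. So one of the siblings is heavy at some $J'\supset J$. Take the smallest such $J'$, and say that $\omega^*$ is heavy there. Since (a) fails for $\omega$, we have $m_J(\omega)\ge\kappa^2$. Since (b) fails for $\omega^*$, we then have $m_J(\omega^*)\ge\kappa^3$.

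Consequently, if $|C_J|\ge2$, every maximal interval containing exactly one point of $C_J$ has $m_J$-measure at least $\kappa^3$. Thus $|C_J|\le\kappa^{-3}$.

\smallskip
\textbf{Step Three: the exceptional set.}
Fix $J_0$ and $\xi$. Let $\Omega$ be the set of intervals that contain $\xi$ and are heavy at $J_0$. For $\omega\in\Omega$ and $\alpha\in\{\kappa,\kappa^2\}$, let $\mathcal K_\alpha(\omega)$ consist of the maximal $J\subset J_0$ with $m_J(\omega^*)\ge\alpha$. The siblings $\omega^*$ are disjoint, so
\begin{equation}\label{e:K}
\sum_{\omega\in\Omega}\ \sum_{J\in\mathcal K_\alpha(\omega)}|J|\le|J_0|/\alpha.
\end{equation}
Suppose that $\omega\in\Omega$ is cleared at $J\subset J_0$. Then, for one of the two values of $\alpha$, we have $m_J(\omega)<\kappa\alpha$ and $J$ lies in a member of $\mathcal K_\alpha(\omega)$. Indeed, in case (a) we must have $J'\subset J_0$, since $\omega$ is heavy at $J_0$. In both cases $J$ lies in a member of $\mathcal K_{\kappa^2}(\omega)$.

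Let $X$ be the set of $x\in J_0$ for which some interval containing both $\xi$ and $b(x)$ either is not heavy at $J_0$, or is cleared at some $J$ with $x\in J\subset J_0$. The first alternative has measure at most $\kappa|J_0|$. By \eqref{e:K}, the second adds at most $2\kappa|J_0|$.

Let $x\in J_0\setminus X$. By \eqref{e:last}, an interval containing $\xi$ and $b(x)$ meets $C_J$ whenever $x\in J\subset J_0$. By upward induction, it contains $c_{J,x}$. So for these $J$,
\begin{equation}\label{e:near}
\rho(c_{J,x},\xi)\le\rho(b(x),\xi).
\end{equation}

\smallskip
\textbf{Step Four: the family $\mathcal J$.}
Let $r_0:=\inf_{\omega\in\Omega}|\omega|$. Let $\mathcal K$ consist of the pairs
\[ (J_0,r_0);\qquad(J_0,\rho(c,\xi)),\ c\in C_{J_0};\qquad(J',2|\omega|),\ \omega\in\Omega,\ J'\in\mathcal K_{\kappa^2}(\omega). \]
We claim that if $x\notin X$ and $x\in J\subset J_0$, then some $(J',r)\in\mathcal K$ satisfies
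\begin{equation}\label{e:claim}
J\subset J',\qquad\rho(c_{J,x},\xi)\le r\le\rho(b(x),\xi).
\end{equation}
Write $c=c_{J,x}$. If $c\in C_{J_0}$, or if $\rho(c,\xi)\le r_0$, the claim follows from \eqref{e:near} and the definition of $X$. Otherwise $c\in\omega^*$ for some $\omega\in\Omega$. Moreover $c$ was added at some $J''$ with $J\subset J''\subsetneq J_0$, inside a heavy interval $\omega_1$ missing $C_{\hat J''}$. If $\omega_1\subset\omega^*$, then $\omega^*$ is heavy at $J''$, and $r=2|\omega|$ works. If not, then $\omega_1\supset\omega$, so $\omega_1$ meets $C_{J_0}$. By \eqref{e:last}, some $\omega_2\supset\omega_1$ was cleared between $J_0$ and $J''$. Since $x\notin X$, we have $b(x)\notin\omega_2$, and $r=2|\omega_2|$ works.

Let $\mathcal J$ consist of $J_0$ and, for each $(J',r)\in\mathcal K$, the maximal $J\subset J'$ with $|J|^kr\le s$. By \eqref{e:K} and Step Two, its total length is at most $4\kappa^{-3}|J_0|$.

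If \eqref{e:one} holds with $J_1=J_0$, we are done. Otherwise, let $J\ni x$ be the smallest interval violating it. By \eqref{e:near}, $J\supsetneq J_*$. The pair from \eqref{e:claim} then has $|J_*|^kr\le s<|J|^kr$. It therefore contributes an interval $J_1\in\mathcal J$ with $J_*\subset J_1\subsetneq J$, as required.
\end{proof}

\subsection{All Coefficients}

\begin{lemma}\label{l:all}
Let $1\le k\le d+1$ and $0<\kappa\le1/2$. There are $N\le\kappa^{-O(1)}$ and $2^{d+1-k}$ branching systems of width $N$, with labels of degree at most $d-k$, with the following property. For all $J_0\in\D$, $\lambda\in\mathscr P_d$ and $s>0$, there are a set $X$ with $|X|\lesssim\kappa|J_0|$, and a family $\mathcal J$ of subintervals of $J_0$ of total length at most $N|J_0|$. If
\[ x\in J_*\subset J_0,\qquad x\notin X,\qquad\|Q_x-\lambda\|_{J_*}\le s, \]
then, for one of the systems and some $J_1\in\mathcal J$ containing $J_*$,
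\begin{equation}\label{e:all}
\sup_J|q_{J,x}-\lambda^{(k)}|\lesssim s\max(|J|,|J_*|)^{-k}\qquad\text{whenever }x\in J\subset J_1.
\end{equation}
\end{lemma}
\begin{proof}
We induct downwards on $k$. For $k=d+1$, take $q_{J,x}=0$ and $\mathcal J=\{J_0\}$.

Take one of the systems for $k+1$, of width $N$. Let $p_{J,x}$ be the primitive of its label which agrees with $p_{\hat J,x}$ at the center of $J$, or vanishes there if $J=I$. This primitive depends only on the cell. With $J_x$ the minimal interval containing $x$, put
\[ b(x):=Q_x^{(k)}(x)-p_{J_x,x}(x). \]
Apply Lemma \ref{l:one} to $b$, with parameter $\kappa/N^2$, in each of the two grids. Intersect the new cells with the old ones, and use the labels $q_{J,x}:=p_{J,x}+c_{J,x}$.

Suppose that the conclusion for $k+1$ holds for $x$ and $J_*$, with this system and an interval $J_1$. Let $\xi$ be the value of $\lambda^{(k)}-p_{J_1,x}$ at the center of $J_1$. Integrating the inductive bound one scale at a time, we get, for $x\in J\subset J_1$,
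\begin{equation}\label{e:prim}
\sup_J|p_{J,x}+\xi-\lambda^{(k)}|\lesssim s\sum_{J'\supset J}|J'|\max(|J'|,|J_*|)^{-k-1}\lesssim s\max(|J|,|J_*|)^{-k}.
\end{equation}
Markov's inequality gives $|Q_x^{(k)}(x)-\lambda^{(k)}(x)|\lesssim s|J_*|^{-k}$. So, by \eqref{e:prim} and \eqref{e:third}, one of the grids has $\rho(b(x),\xi)\le Cs|J_*|^{-k}$.

For each system and each $J_1$ there are at most $N$ values of $\xi$. For each of them, apply the conclusion of Lemma \ref{l:one} on $J_1$, with $Cs$ in place of $s$. Add the resulting exceptional sets to $X$; their total measure is $\lesssim N\cdot\kappa N^{-2}\cdot N|J_0|=\kappa|J_0|$. Let the new family $\mathcal J$ be the union of the resulting families. Then \eqref{e:one} and \eqref{e:prim} give \eqref{e:all}.
\end{proof}

\subsection{The Cluster Trees}
Take one of the $2^d$ systems of Lemma \ref{l:all} with $k=1$, and set $\delta:=\kappa/N^2$. Let $H_l(x)$ be the smallest $J\ne I$ containing $x$ with
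\[ |J|\sup_J|q_{J,x}-q_{\hat J,x}|>2^{-l}, \]
and let $H_l(x):=I$ if there is none. Then $H_{l}(x)\subset H_{l-1}(x)$. Summing a geometric series gives
\begin{equation}\label{e:drift}
|J|\sup_J|q_{J,x}-q_{H_l(x),x}|\le2\cdot2^{-l}\qquad\text{for }x\in J\subset H_l(x).
\end{equation}
Write $x\sim_lx'$ if $H_l(x)=H_l(x')$ and the two points lie in the same cell of that interval. A cell determines all the cells above it. Therefore
\begin{equation}\label{e:cell}
\text{if $x,x'$ share a cell of $J$, and $J\subset H_l(x)\cap H_l(x')$, then $x\sim_lx'$.}
\end{equation}
In particular, $\sim_l$ refines $\sim_{l-1}$.

Let $E$ be a class of $\sim_l$, with interval $H$ and label $q$. Each maximal $J\subset H$ with $|E\cap J|\ge\delta|J|$ defines a cluster $\theta\in\Theta_l$, with
\[ J_\theta:=J,\qquad E_\theta:=E\cap J,\qquad\lambda_\theta':=q. \]
The inclusions in \eqref{e:nest} follow from refinement. These data are independent of $l$ for $l$ near $-\infty$, and also for $l$ near $+\infty$. Near $-\infty$, fix the constant terms independently of $l$. After that, make $\lambda_\theta$ agree with $\lambda_{\hat\theta}$ at the center of $J_\theta$. Then only finitely many triples occur, and \eqref{e:drift} gives the last part of \eqref{e:nest}.

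In \eqref{e:pack}, the clusters with $J_\theta\subset R$ contribute at most $|R|/\delta$, by disjointness. By \eqref{e:cell}, at most $N$ other clusters meet $R$. So the tree has size $N+1/\delta\le\kappa^{-O(1)}$.

Finally, given $J_0,\lambda,l$, apply Lemma \ref{l:all} with $s=c_02^{-l}$. For each system and each $J_1\in\mathcal J$, the points $x\in J_1$ with $J_1\subset H_l(x)$ fall into at most $N$ classes, by \eqref{e:cell}. Add to $X$ those points whose class has density less than $\delta$ in $J_1$. This adds measure $\lesssim\delta N^2|J_0|=\kappa|J_0|$. Call the result $X_\kappa(J_0,\lambda,l)$.

Let $x\in J_*\subset J_0$ lie outside this set, with $\|Q_x-\lambda\|_{J_*}\le s$. Take the system and the interval $J_1$ from \eqref{e:all}. If $c_0$ is small, \eqref{e:all} forces $J_1\subset H_l(x)$. So the class of $x$ has density at least $\delta$ in $J_1$, and $x\in E_\theta$ for some $\theta\in\Theta_l$ with $J_*\subset J_1\subset J_\theta$. By \eqref{e:all} and \eqref{e:drift},
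\[ \|Q_x-\lambda_\theta\|_{J_*}\le O(s)+2\cdot2^{-l}\le3\cdot2^{-l}. \]
Thus the tree covers $(x,J_*,l)$, and Theorem \ref{t:trees} is proved. \qed

\end{document}
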